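\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HC}{\mathbf{H}^2_{\C}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Knot complements with no spherical CR uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there is a finite sequence $\bb$ of positive integers such that no two-bridge knot complement whose continued fraction contains $\bb$, and no once-punctured torus bundle whose monodromy contains $\bb$, admits a spherical CR uniformization. The uniformizable manifolds therefore form an exponentially small proportion of each family. We assume neither geometric finiteness nor any condition on the peripheral holonomy.
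\end{abstract}

\maketitle

\section{Introduction}

Which 3-manifolds appear at infinity of a complex hyperbolic orbifold? For cusped hyperbolic 3-manifolds, this question has been studied through a growing list of examples. Schwartz found the first one, the Whitehead link complement~\cite{S1}, and proved a Dehn surgery theorem~\cite{S2}. Deraux and Falbel treated the figure eight knot~\cite{DF}. Parker and Will gave a second uniformization of the Whitehead link complement~\cite{PW}, from which Acosta obtained infinitely many once-punctured torus bundles~\cite{A1}. More recent examples can be found in~\cite{JWX,MX1,MX2,QA}.

Much less is known in the other direction. Goldman showed that closed Euclidean and Sol manifolds carry no spherical CR structure~\cite{G1}. There is no such obstruction for open orientable 3-manifolds, since they all immerse in $S^3$. Deraux~\cite{D} found very few discrete representations in the census of Falbel, Koseleff and Rouillier~\cite{FKR}. He noticed that the cusped examples then known all had a small Seifert Dehn filling, and pointed out the lack of evidence for non-existence in other cases. To our knowledge, no orientable cusped hyperbolic 3-manifold has since been proved to admit no uniformization.

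We prove that non-existence is the rule in the two families that contain the manifolds studied in~\cite{D}. These are the two-bridge knot complements (such as \verb|m004| and \verb|m015|) and the once-punctured torus bundles (such as \verb|m004| and \verb|m009|).

For a discrete group $\Gamma\subset PU(2,1)$, we write $\Lambda_\Gamma\subset\partial\HC$ for its limit set and $\Omega_\Gamma$ for the complement of $\Lambda_\Gamma$.

\begin{dfn}\label{dfn:unif}
A \emph{spherical CR uniformization} of a 3-manifold $M$ is a homeomorphism $M\simeq\Gamma\backslash\Omega_\Gamma$, where $\Gamma\subset PU(2,1)$ is discrete, has only isolated fixed points in $\HC$, and is the image of the holonomy representation of $\pi_1(M)$.
\end{dfn}

The last condition says that $\Omega_\Gamma$ is connected.

Both families are described by sequences of positive integers. A two-bridge knot is given by a continued fraction $[a_1,\dots,a_m]\in(0,1)$ with odd denominator. A hyperbolic once-punctured torus bundle has monodromy
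$$
\pm\begin{pmatrix}1&0\\1&1\end{pmatrix}^{a_1}\begin{pmatrix}1&1\\0&1\end{pmatrix}^{a_2}\cdots\begin{pmatrix}1&1\\0&1\end{pmatrix}^{a_m},
$$
and in that case we extend $(a_i)$ periodically. We say that the manifold \emph{contains} a finite sequence $\bb$ if $\bb$ occurs as a block of consecutive terms of $(a_i)$.

\begin{thm}\label{thm:main}
There is a finite sequence $\bb$ of positive integers such that no two-bridge knot complement and no once-punctured torus bundle containing $\bb$ admits a spherical CR uniformization.
\end{thm}

\begin{cor}\label{cor:count}
There are $C>0$ and $\eta<1$ such that, among the two-bridge knots with crossing number $n$, the proportion with uniformizable complement is at most $C\eta^n$. The same holds for the torus bundles given by words of length $n$ in the two matrices above.
\end{cor}

Theorem~\ref{thm:main} comes from a rigidity statement, which shows that discrete representations are indeed scarce for these manifolds.

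\begin{thm}\label{thm:reps}
There are a finite sequence $\bb$ and finitely many subgroups $\Gamma_1,\dots,\Gamma_s$ of $PU(2,1)$ with the following property. Let $M$ be a manifold in either family that contains $\bb$. Suppose that $\rho:\pi_1(M)\to PU(2,1)$ has discrete, non-elementary image with isolated fixed points, and maps every peripheral element to a parabolic element or to the identity. Then the image of $\pi_1(M)$ (for a knot), or of the fiber group (for a bundle), is conjugate to some $\Gamma_j$.
\end{thm}

The proof does not produce $\bb$ explicitly. In particular it does not decide whether a given small manifold, such as \verb|m015|, is uniformizable.

Here is the plan. In section~\ref{sec:groups} we show that the peripheral holonomy of a uniformization is always parabolic. Each term $a_i$ records a twist about a simple closed curve $c_i$, and in section~\ref{sec:slopes} we bound the translation lengths of these curves. This is a coarse version of an argument of Bowditch~\cite{B}; see also~\cite{M} for the role of the $c_i$ in Kleinian groups, and~\cite{Sc} for actions on Gromov hyperbolic spaces.

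In $PSL_2(\C)$, a long twist is absorbed by a short loxodromic element, whose powers approximate a rank two cusp~\cite{J}. In $PU(2,1)$ this forces the element to be close to a vertical translation, and we show that it cannot happen for six consecutive odd twists (sections~\ref{sec:chains} and~\ref{sec:twists}). One of the six curves must then be parabolic or of bounded order, which is an \emph{algebraic} condition on the representation. A Noetherian argument completes the proof in section~\ref{sec:proofs}.

\section{Discrete groups with isolated fixed points}\label{sec:groups}

We refer to~\cite{G2} for complex hyperbolic geometry. We write $\ell(g)$ for the translation length of $g$, and count the identity as elliptic. The displacement $x\mapsto d(x,gx)$ is convex. If $g$ is not loxodromic and fixes $p\in\partial\HC$, its displacement tends to $0$ along rays to $p$. By the Margulis lemma, there is $\varepsilon_0>0$ such that elements of a discrete group that move a point by less than $\varepsilon_0$ generate an elementary group.

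In a discrete group with isolated fixed points, a non-trivial elliptic element fixes no boundary point. An elementary subgroup is therefore finite, or purely parabolic, or made of loxodromic elements with a common axis and of involutions reversing that axis. In each case its elements of order greater than $2$ (possibly infinite) all have the same fixed points.

The first lemma is close in spirit to the description of cusps by horotubes in~\cite{S2,A2}.

\begin{lem}\label{lem:ends}
Let $M\simeq\Gamma\backslash\Omega_\Gamma$ be a uniformization of a one-cusped hyperbolic manifold, and let $P\subset\Gamma$ be the image of a peripheral subgroup. Then $\Gamma$ is non-elementary, and $P$ is an infinite parabolic group. If $p$ is its fixed point, then $\Omega_\Gamma$ contains arbitrarily large balls of the Heisenberg group $\partial\HC\setminus\{p\}$.
\end{lem}

\begin{proof}
If $\Gamma$ were elementary, $\Omega_\Gamma$ would be simply connected and $\pi_1(M)\simeq\Gamma$ would be virtually nilpotent.

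Let $E\simeq T^2\times[0,\infty)$ be a closed neighborhood of the end of $M$, and let $\tilde E\subset\Omega_\Gamma$ be the component of its preimage with stabilizer $P$. Since $P$ is abelian, $\Lambda_P$ has at most two points and $\Omega_P$ is simply connected. The connected surface $\partial\tilde E$ is $P$-cocompact, hence closed in $\Omega_P$, so it cuts $\Omega_P$ into two components. Let $V$ be the one containing the interior of $\tilde E$.

As $\Omega_\Gamma$ is connected, $\partial\tilde E$ cuts it into exactly two components as well, so $V\cap\Omega_\Gamma$ is the interior of $\tilde E$. Thus the open set $V$ misses the orbit of a point lying over $M\setminus E$. That orbit accumulates at every point of $\Lambda_\Gamma$, so $V\cap\Lambda_\Gamma=\emptyset$. It follows that $\tilde E=V\cup\partial\tilde E$, and $E$ is a closed non-compact subset of $P\backslash\Omega_P$.

This quotient is compact when $P$ is finite or contains a loxodromic element. So $P$ is parabolic, and it acts by isometries of a left-invariant Riemannian metric on the Heisenberg group. Since $E$ is closed and non-compact, it contains points arbitrarily far from its compact boundary.
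\end{proof}

\begin{lem}\label{lem:margulis}
Fix $o\in\HC$ and $L>0$.
\begin{enumerate}
\item There is an open neighborhood $U$ of the identity such that $\Gamma\cap U=\{1\}$ for every non-elementary discrete group $\Gamma$ with isolated fixed points that is generated by elements moving $o$ by at most $L$.
\item There is $L'$ such that, if two parabolic elements of a discrete group have distinct fixed points, and each moves both $x$ and $x'$ by at most $L$, then $d(x,x')\leq L'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $U$ containing no involution, and so small that $u$ and $huh^{-1}$ move $o$ by less than $\varepsilon_0$ whenever $u\in U$ and $d(o,ho)\leq L$. If $1\neq u\in\Gamma\cap U$ and $h$ is a generator, then $u$ and $huh^{-1}$ have the same fixed points. So $\Gamma$ preserves the fixed set of $u$, and is elementary.

(2) Otherwise, take a sequence with $d(x,x')\to\infty$ and conjugate the midpoint of $[x,x']$ to $o$. Along a subsequence, the two elements converge to non-loxodromic isometries with bounded displacement along a geodesic through $o$. These limits fix the geodesic pointwise, which contradicts the Margulis lemma.
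\end{proof}

Every elliptic element has a positive power in $U$. Hence, if elements of groups as in (1) converge to an elliptic element, their orders are eventually bounded.

\section{Slopes and their lengths}\label{sec:slopes}

\subsection{Slopes}
Let $\Sigma$ be the once-punctured torus or the four-punctured sphere. Its essential simple closed curves, or \emph{slopes}, correspond to primitive vectors of $\Z^2$ up to sign, and every element of $GL_2(\Z)$ is induced by a homeomorphism of $\Sigma$. Two slopes $c,c'$ are \emph{adjacent} if they form a basis. The slopes $c'+kc$, $k\in\Z$, form the \emph{fan} of $c$.

On the torus, generators $A,B$ of $\pi_1(\Sigma)$ are \emph{adapted} to $(c,c')$ if they represent $c$ and $c'$. The fan is then represented by the $BA^k$, and the puncture by $[A,B]=[A,BA^k]$.

On the sphere, we use standard generators $(x_1,x_2,x_3,x_4)$ with $x_1x_2x_3x_4=1$, one around each puncture. They are \emph{adapted} to $(c,c')$ if $x_1x_2$ represents $c$ and $x_2x_3$ represents $c'$. The \emph{rotation} $(x_2,x_3,x_4,x_1)$ is then adapted to $(c',c)$. Writing $c=x_1x_2$, set
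\begin{equation}\label{eq:fan}
s_{2j}=c^jx_2c^{-j},\qquad s_{2j+1}=c^jx_1c^{-j}.
\end{equation}
The quadruples $(s_{k+1},s_k,x_3,x_4)$ are the images of the original one under half twists, and the fan is represented by the $s_kx_3$.

A sequence $(a_i)$ defines \emph{pivots}
$$
c_0=(1,0),\qquad c_1=(0,1),\qquad c_{i+1}=c_{i-1}+a_ic_i .
$$
For a two-bridge knot, $\Sigma$ is the bridge sphere, and the knot group is the quotient of $\pi_1(\Sigma)$ by $c_0$ and $c_{m+1}$ (see~\cite{LS}). For a bundle, $\Sigma$ is the fiber, the pivots are indexed by $\Z$, and the monodromy shifts them by $m$.

\begin{dfn}
A representation $\rho:\pi_1(\Sigma)\to SU(2,1)$ is \emph{admissible} if its image in $PU(2,1)$ is discrete and non-elementary, with isolated fixed points, and the punctures are mapped to parabolic elements. On the sphere, we also require that two punctures be labelled $+$ and two be labelled $-$, so that for some $z\in\C$ the $\rho(x_i)$ have trace $z$ or $\bar z$ according to their label.
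\end{dfn}

We usually drop $\rho$ from the notation, and types and orders of elements always refer to $PU(2,1)$. On the sphere, a slope is \emph{parallel} if it separates the $+$ punctures from the $-$ punctures, and \emph{antiparallel} otherwise. The parallel slopes form one of the three classes modulo $2$.

A representation as in Theorem~\ref{thm:reps} gives an admissible one. For a knot, it lifts to $SU(2,1)$ because $H^2(M,\Z/3)=0$. The $x_i$ are meridians, two of each orientation, and they are not killed since they normally generate. For a bundle, the image of the fiber group is normal with cyclic quotient, hence non-trivial and non-elementary. In particular it is not abelian, so $[A,B]$ is not killed.

\subsection{Lengths}

\begin{lem}\label{lem:lengths}
There is a constant $C$ such that the following hold for every admissible representation and all adjacent slopes $c,c'$.
\begin{enumerate}
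\item If $\ell(c)\geq C$, there is $\kappa\in\R$ such that $\bigl|\ell(c'+kc)-|k-\kappa|\,\ell(c)\bigr|\leq C$ for all $k$.
\item If $c$ is loxodromic, so is $c'+kc$ for $|k|$ large.
\item If $\ell(c),\ell(c')\leq L$, then generators adapted to $(c,c')$ all move some point by a distance bounded in terms of $L$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F(g)$ be the convex set of points moved by at most $\ell(g)+C_0$, for a large fixed $C_0$. We use two standard facts about Gromov hyperbolic spaces (see~\cite{CDP}).
\begin{itemize}
\item[(a)] $d(x,gx)=\ell(g)+2d(x,F(g))+O(1)$, and the midpoint of $[x,gx]$ is within $O(1)$ of $F(g)$.
\item[(b)] A broken geodesic is a quasi-geodesic if each side exceeds the sum of the Gromov products at its two ends by a large enough constant. If these products are $O(1)$, it stays within $O(1)$ of a geodesic.
\end{itemize}
Suppose $\ell(g),\ell(h)\leq L$. Then, with a constant depending on $L$,
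\begin{equation}\label{eq:product}
\ell(gh)=2d(F(g),F(h))+O(1).
\end{equation}
This is clear if the two sets are close. If they are far apart, join them by a nearly shortest segment $[x,y]$, with $x\in F(g)$ and $y\in F(h)$. By (a), the broken geodesic $\dots,h^{-1}x,y,x,gy,\dots$ has bounded Gromov products. Up to bounded error $gh$ shifts it by two sides, so by (b) it follows the axis of $gh$. This gives~\eqref{eq:product}. It also shows that $F(g)$ and $F(h)$ come within $O(1)$ of the axis. Their projections to the axis have diameter $O(1)$, because the displacement of $g$ grows linearly along both sides at $x$, and likewise for $h$ at $y$.

(1) On the sphere, apply this to $c=x_1x_2$ and to $c^{-1}=x_3x_4$. Each $F(x_i)$ is close to the axis of $c$ and projects near a single point of it. By~\eqref{eq:fan}, $F(s_k)$ sits at position $k\ell(c)/2+O(1)$ relative to $F(x_2)$, uniformly in $k$. Now apply~\eqref{eq:product} to $s_kx_3$.

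On the torus, let $\alpha$ be the axis of $A$. The product of $A$ and $BA^{-1}B^{-1}$ is not loxodromic. By (b), $\alpha$ and $B\alpha$ must run within $O(1)$ of each other, in the same direction, for a length at least $\ell(A)/2$. So, up to bounded error, $B$ shifts a long segment of $\alpha$ along $\alpha$ by some amount $\beta$. Then $BA^k$ shifts a long segment by $\beta+k\ell(A)$, and (b) gives $\ell(BA^k)=|\beta+k\ell(A)|+O(1)$.

(2) On the sphere, discreteness implies that no $x_i$ fixes an endpoint of the axis of $c$. So each $F(x_i)$ has bounded projection to that axis, and $d(F(s_k),F(x_3))\to\infty$. On the torus, $B$ maps neither endpoint of $\alpha$ to the other, since the group is discrete and non-elementary. Hence $BA^k$ is loxodromic for $|k|$ large.

(3) On the sphere, \eqref{eq:product} shows that $F(x_i)$ is close to $F(x_{i+1})$ for all $i$ modulo $4$. Since quadrilaterals are thin, some point is close to three of these convex sets. It has bounded displacement under three generators, hence under the fourth. On the torus, \eqref{eq:product} applied to $[A,B]$ gives $x\in F(A)$ with $Bx$ close to $F(A)$. The midpoint of $[x,Bx]$ is close to both $F(A)$ and $F(B)$.
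\end{proof}

\begin{prop}\label{prop:pivots}
There is a universal constant $L_0$ such that every pivot has length at most $L_0$, for every $M$ in either family and every representation as in Theorem~\ref{thm:reps}.
\end{prop}

\begin{proof}
The lengths of the pivots form a periodic sequence, or a finite sequence that vanishes at both ends. Let $\ell=\ell(c_i)$ be the largest, and suppose $\ell>10C$. Let $\kappa$ be given by Lemma~\ref{lem:lengths}(1) for $c=c_i$ and $c'=c_{i-1}$. One of $\kappa$ and $a_i-\kappa$ is at least $1/2$. Reversing the sequence if needed, we may assume $\lambda=(a_i-\kappa)\ell\geq\ell/2$.

Then $\ell(c_{i+1})\geq\lambda-C>C$, so $c_{i+1}$ is not the last pivot, and $\ell(c_i+c_{i+1})\geq\ell+\lambda-C$. By Lemma~\ref{lem:lengths}(1) again, $k\mapsto\ell(c_i+kc_{i+1})$ is within $C$ of a convex function. That function is larger at $1$ than at $0$, so it increases for $k\geq1$. Hence $\ell(c_{i+2})\geq\ell+\lambda-3C>\ell$, a contradiction.
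\end{proof}

\section{Chains of vertical translations}\label{sec:chains}

This section contains a matrix computation, which is needed only for the sphere. We use the Hermitian form $\langle X,Y\rangle=X_1\bar Y_3+X_2\bar Y_2+X_3\bar Y_1$, and the null vector $v=(1,0,0)$. Set
$$
n(e,w)=\begin{pmatrix}1&-\bar e&w\\0&1&e\\0&0&1\end{pmatrix},\qquad
W(m)=\begin{pmatrix}0&0&1/\bar m\\0&\lambda&0\\m&0&0\end{pmatrix},
$$
where $2\Re w=-|e|^2$ and $\lambda=-\bar m/m$. The $n(e,w)$ are the Heisenberg translations fixing $v$. They multiply by $n(e,w)n(e',w')=n(e+e',w+w'-\bar ee')$, and the non-trivial ones with $e=0$ are called \emph{vertical}.

An element $g\in SU(2,1)$ that does not fix $[v]$ has $m=m(g)=g_{31}\neq0$. It is uniquely of the form $n_+W(m)n_-^{-1}$, where $n_\pm$ are Heisenberg translations. Define $e(g)$ and $w(g)$ by $n_-^{-1}n_+=n(e(g),w(g))$. Then $\tr g=mw(g)+\lambda$, so
\begin{equation}\label{eq:e}
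|e(g)|^2=-2\Re\Bigl(\frac{\tr g}{m}+\frac{\bar m}{m^2}\Bigr).
\end{equation}
We have $e(g^{-1})=-e(g)$. Moreover $e(g)$ does not change when $g$ is conjugated by a Heisenberg translation, or multiplied by a vertical translation or by a cube root of unity. Given any vertical translation $T$, we can choose coordinates in which $T=n(0,\pm i)$. We then say that we work \emph{at} $T$, and we have
\begin{equation}\label{eq:m}
\tr(Tg)=\tr g\pm i\,m(g).
\end{equation}

\begin{lem}\label{lem:matrix}
Let $y'=yT'$, where $T'$ is a unipotent matrix conjugate to a vertical translation, with fixed point $[v']$. Let $m,\lambda,e,w$ and $m',\lambda',e',w'$ be the invariants of $y$ and $y'$, and assume $mm'\neq0$ and $\lambda\neq\lambda'$. Set
$$
\Pi=\frac{(m'-m)(\lambda'-\lambda)}{mm'},\qquad
\sigma=\left|\frac{\langle v,v'\rangle}{\langle v,yv'\rangle}\right|+\left|\frac{\langle v,yv'\rangle}{\langle v,v'\rangle}\right|.
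$$
Then
\begin{equation}\label{eq:dist}
|e'-e|^2=\sigma|\Pi|-2\Re\Pi .
\end{equation}
Suppose also that $m'=\zeta m$ and $\tr y'=\zeta\tr y$, for a primitive cube root of unity $\zeta$. Then $\Pi=3\bar m/m^2$ and $|e|=|e'|\neq0$. The ratio $\delta=|e'-e|^2/|e|^2$ satisfies
\begin{equation}\label{eq:delta}
(3-\delta)\sigma^2=3(4-\delta),\qquad \delta<3.
\end{equation}
\end{lem}

\begin{proof}
Write $y=n_+W(m)n_-^{-1}$ and $y'=n_+PW(m')Q^{-1}n_-^{-1}$, with $P=n(d_+,p)$ and $Q=n(d_-,q)$. Since $y'-y$ has rank one, so does
$$
PW(m')-W(m)Q=\begin{pmatrix}m'p&-\lambda'\bar d_+&*\\ m'd_+&\lambda'-\lambda&-\lambda d_-\\ m'-m&m\bar d_-&-mq\end{pmatrix}.
$$
Set $\gamma=\lambda'/(\lambda'-\lambda)$, and note that $\Re\gamma=1/2$. Three of the $2\times2$ minors give
$$
d_+\bar d_-=\Pi\neq0,\qquad p=-\gamma|d_+|^2,\qquad \bar q=-\gamma|d_-|^2 .
$$
We also have $|mm'p|=|\langle y'v,yv\rangle|$ and $|mm'q|=|\langle y'^{-1}v,y^{-1}v\rangle|$. Hence $|d_+/d_-|=|\langle v,v'\rangle/\langle v,yv'\rangle|$, and $D=|d_+|^2+|d_-|^2$ equals $\sigma|\Pi|$. Finally, the identity $n(e',w')=Q^{-1}n(e,w)P$ reads
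\begin{equation}\label{eq:heis}
e'-e=d_+-d_-,\qquad \bar ed_+-e\bar d_-=w-w'+\Pi-\gamma D .
\end{equation}
The first equation gives~\eqref{eq:dist}.

Under the extra hypothesis we get $\lambda'=\zeta\lambda$, $w'=w$, $\Pi=3\bar m/m^2$ and $|\gamma|^2=1/3$. In particular $|e'|=|e|$. If $e=0$, then $d_+=d_-$ and $D=2\Pi$, and~\eqref{eq:heis} gives $\gamma=1/2$, which is false. So $e\neq0$.

Any two complex numbers $X,Y$ satisfy
$$
(|X|^2+|Y|^2)^2-4|XY|^2=(|X|^2+|Y|^2)\,|X-Y|^2+2\Re\bigl((X-Y)^2\,\overline{XY}\bigr).
$$
Take $X=\bar ed_+$ and $Y=e\bar d_-$, so that $X-Y=\Pi-\gamma D$. Dividing by $|e|^2$ and using $\gamma^2=\gamma-1/3$, we find
\begin{equation}\label{eq:cubic}
|e|^2\,(D^2-4|\Pi|^2)=(D-2\Re\Pi)\,(D^2/3-|\Pi|^2).
\end{equation}
As $D-2\Re\Pi=\delta|e|^2$, this is the equation in~\eqref{eq:delta}. Since $\delta\leq4$ and $\sigma>0$, it forces $\delta<3$.
\end{proof}

Parabolic elements, and their limits, have trace $z=2e^{i\theta}+e^{-2i\theta}$ for some real $\theta$. Writing $\xi=\Re z$ and $\nu=|z|^2$, we have
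\begin{equation}\label{eq:deltoid}
\xi=2\cos^2\theta+2\cos\theta-1,\qquad \nu=5+4\cos3\theta,\qquad 8\Re z^3=\nu^2+18\nu-27 .
\end{equation}

\begin{dfn}
A \emph{cusped quadruple} is $(x_1,x_2,x_3,x_4)\in SU(2,1)^4$ with product $1$ and with the following properties. Two entries are labelled $+$ and have a trace $z$ as above, and two are labelled $-$ and have trace $\bar z$. In $PU(2,1)$, the products $x_1x_2$ and $x_2x_3$ are conjugate to vertical translations, and no $x_i$ fixes either of their fixed points. An \emph{odd twist} replaces the quadruple by
$$
(t\,x_1x_2x_1^{-1}t^{-1},\ t\,x_1t^{-1},\ x_3,\ x_4),
$$
where $t$ is a Heisenberg translation fixing the fixed point of $x_1x_2$. It exchanges the first two labels.
\end{dfn}

\begin{prop}\label{prop:chain}
There are no cusped quadruples $Q_1,Q_2,Q_3$ such that $x_1x_2$ is parallel in $Q_1$, the quadruple $Q_2$ is an odd twist of $Q_1$, and $Q_3$ is an odd twist of the rotation of $Q_2$.
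\end{prop}

\begin{proof}
Given a cusped quadruple, let $T$ and $T'$ be the unipotent lifts of $x_1x_2$ and $x_2x_3$. Let $y$ be $x_2^{-1}$ times any cube root of unity. Then $Ty$, $yT'$ and $TyT'$ are lifts of $x_1$, $x_3$ and $x_4^{-1}$. Working at $T$, we have $e(x_1)=-e(x_2)$ and $e(x_3)=-e(x_4)$. When $|e(x_2)|=|e(x_3)|\neq0$, set
$$
\delta=|e(x_2)+e(x_3)|^2/|e(x_2)|^2=|e(yT')-e(y)|^2/|e(y)|^2 .
$$
An odd twist changes the sign of $e(x_2)$, so \emph{it replaces $\delta$ by $4-\delta$}.

If $x_2x_3$ is antiparallel, write $T'=\zeta x_2x_3$ with $\zeta^3=1$. Then
\begin{equation}\label{eq:anti}
\tr(yT')=\zeta\tr y,\qquad \tr(TyT')=\zeta\tr(Ty).
\end{equation}
Here $\zeta\neq1$, by~\eqref{eq:m} at $T'$, since $y$ does not fix the fixed point of $T'$. By~\eqref{eq:m} at $T$ we get $m(yT')=\zeta m(y)$, so all of Lemma~\ref{lem:matrix} applies. This is the case for $Q_1$, $Q_2$ and $Q_3$.

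\smallskip\noindent\textbf{The first twist.}
In $Q_1$ and $Q_2$, the elements $x_1$ and $x_2$ have the same trace. So we can choose $y$ with $\tr(Ty)=\overline{\tr y}$. From now on $z$ denotes $\tr y$, which is the same for both quadruples. By~\eqref{eq:m}, $m=m(y)$ is real. With $E=|e(y)|^2>0$, equation~\eqref{eq:e} gives
$$
\Pi=3/m,\qquad E=-\tfrac23(\xi+1)\Pi .
$$
Let $\delta_1,\delta_2$ be the invariants of $Q_1,Q_2$. They are both less than $3$ and add up to $4$, so neither vanishes. By~\eqref{eq:cubic}, both numbers $D_j=2\Pi+\delta_jE$ are roots of
$$
D^2-3ED-3\Pi^2-6E\Pi=0 .
$$
If they were distinct, their sum would give $4\Pi+4E=3E$, that is $\xi=5$. This is impossible since $|z|\leq3$. So $\delta_1=\delta_2=2$, and~\eqref{eq:delta} gives $\sigma=\sqrt6$. Now $\sqrt6\,|\Pi|=2\Pi+2E$, which means that
\begin{equation}\label{eq:xi}
\xi=(2\pm3\sqrt6)/4 .
\end{equation}
By~\eqref{eq:deltoid}, this leaves three values of $\cos\theta$, listed in Table~\ref{tab}. For each of them $\nu\neq3$, and $z$ is neither real nor purely imaginary.

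\smallskip\noindent\textbf{The second twist.}
We now work at the translation $T'$ of $Q_2$, which is antiparallel. By~\eqref{eq:m} and~\eqref{eq:anti}, each lift $g$ of each $x_i^{\pm1}$ has $m(g)=\pm\sqrt3\,\omega\tr g$ for some primitive cube root of unity $\omega$. Then~\eqref{eq:e} and~\eqref{eq:deltoid} give
$$
|e(g)|^2=\pm\frac1{\sqrt3}\Bigl(1-\frac{2\Re z^3}{\nu^2}\Bigr)=\pm\sqrt3\,\epsilon,\qquad\text{where }\epsilon=\frac{(\nu-3)^2}{4\nu^2}.
$$
So the sign is always $+$. In particular $m(y)=\sqrt3\,\omega z$ and $m(Ty)=\sqrt3\,\omega\bar z$, with the same $\omega$.

Apply Lemma~\ref{lem:matrix} at $T'$ to $y$ and $Ty=y\,(y^{-1}Ty)$. The two terms of $\sigma$ are exchanged, so we still have $\sigma=\sqrt6$, while $\Pi$ becomes $-8\xi(\nu-\xi^2)/(\sqrt3\,\nu^2)$. The invariant of the rotation of $Q_2$ is $|e(Ty)-e(y)|^2/|e(y)|^2$, because now $e(x_3)=-e(x_2)$ and $e(x_4)=-e(x_1)$. By~\eqref{eq:dist} it equals $1+u$, where
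$$
u=\frac{32\,(\nu-\xi^2)\,(\sqrt6\,|\xi|+2\xi)}{3(\nu-3)^2}-1 .
$$
So $Q_3$ has $\delta=3-u$. On the other hand, the formula for $m(g)$ shows that for $Q_3$ we have $|\Pi|^2=3/\nu$ and $2\Re\Pi=\sqrt3(1-3\epsilon)$. By~\eqref{eq:dist}, $\sigma^2=\nu(1-u\epsilon)^2$ for $Q_3$, and~\eqref{eq:delta} becomes
$$
u\nu(1-u\epsilon)^2=3(1+u).
$$
Table~\ref{tab} shows that this fails in all three cases.
\end{proof}

\begin{table}[htbp]
\centering
\begin{tabular}{rrrrcc}
$\xi$ & $\cos\theta$ & $\nu$ & $u$ & $u\nu(1-u\epsilon)^2$ & $3(1+u)$\\ \hline
$2.3371$ & $0.8851$ & $5.474$ & $-0.793$ & $-4.70$ & $0.62$\\
$-1.3371$ & $-0.2146$ & $7.417$ & $0.850$ & $5.39$ & $5.55$\\
$-1.3371$ & $-0.7854$ & $6.674$ & $1.321$ & $7.14$ & $6.96$
\end{tabular}
\medskip
\caption{The three cases allowed by~\eqref{eq:xi}, rounded. Here $\cos\theta=(-1\pm\sqrt{3+2\xi})/2$.}\label{tab}
\end{table}

\section{Long twists}\label{sec:twists}

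\begin{lem}\label{lem:powers}
Let $\rho$ be admissible. Suppose that generators adapted to $(c,c')$ move $o$ by at most $L$, and that $\ell(c'+kc)\leq L$. Then the following elements move $o$ by a distance bounded in terms of $L$ only:
\begin{enumerate}
\item on the torus, $A^k$;
\item on the sphere, $s_k$ and $s_{k+1}$, provided $x_3,x_4$ have distinct fixed points;
\item on the sphere, $c^{\lfloor k/2\rfloor}$, provided that in addition $x_1,x_2$ have distinct fixed points.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:lengths}(3), the twisted generators $(A,BA^k)$ or $(s_{k+1},s_k,x_3,x_4)$ have bounded displacement at some point $o'$.

On the torus, $A$ does not fix the fixed point $p$ of $K=[A,B]$. Otherwise $A$ and $BAB^{-1}$ would both be parabolic with fixed point $p$, and $B$ would fix $p$ as well. So Lemma~\ref{lem:margulis}(2) applies to $K$ and $AKA^{-1}$, and it bounds $d(o,o')$. This gives (1).

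The same lemma, applied to $x_3$ and $x_4$, gives (2). By~\eqref{eq:fan}, $x_1$ and $x_2$ then have bounded displacement at $c^{-\lfloor k/2\rfloor}o$ as well as at $o$, and (3) follows in the same way.
\end{proof}

\begin{prop}\label{prop:twist}
For every $L$ there is $N$ with the following property. For all odd $a_1,\dots,a_6\geq N$ there is $f$ such that every admissible representation with $\ell(c_0),\dots,\ell(c_7)\leq L$ maps one of $c_1,\dots,c_6$ to a parabolic element or to an element of order at most $f$.
\end{prop}

\begin{proof}
Suppose not. Then for each $k$ there are odd $a_1,\dots,a_6\geq k$ that admit counterexamples for every $f$. In a counterexample on the sphere, the two generators on either side of $c_j$ ($1\leq j\leq6$) have distinct fixed points, since otherwise $c_j$ would be parabolic or trivial.

Conjugate each counterexample using Lemma~\ref{lem:lengths}(3), and apply Lemma~\ref{lem:powers} six times. We find that the generators adapted to the successive pairs of pivots all lie in a compact set depending only on $L$. So do the powers $c_j^{m_j}$ that realize the twists, where $|m_j|\geq(a_j-1)/2$.

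For fixed $k$, let $f\to\infty$ along a convergent subsequence. By Lemma~\ref{lem:margulis}, the limits of $c_1,\dots,c_6$ are not elliptic. We can therefore choose a counterexample $\rho_k$ such that, for each $j$:
\begin{itemize}
\item $\rho_k(c_j)$ has order greater than $k|m_j|$, possibly infinite;
\item there is a non-elliptic $g_{j,k}$ such that $g_{j,k}$ and $g_{j,k}^{m_j}$ are within $1/k$ of $\rho_k(c_j)$ and $\rho_k(c_j)^{m_j}$.
\end{itemize}
Pass to a subsequence along which the labels are constant, all the adapted generators converge, $\rho_k(c_j)\to T_j$ and $\rho_k(c_j)^{m_j}\to t_j$. We drop the index $j$ in the next two steps.

\smallskip\noindent\textbf{$T$ is a vertical translation.}
Being non-elliptic, $g_k$ preserves a plane in $\C^3$ on which its two eigenvalues have the same argument. Up to a unit scalar, it acts there by an operator $h$ with eigenvalues $e^{\pm r}$, $r\geq0$. The Cayley--Hamilton theorem gives
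$$
h^m-\cosh(mr)=\frac{\sinh(mr)}{\sinh r}\,(h-\cosh r),
$$
where the ratio is $m$ when $r=0$. As $h^m$ is bounded, so is $mr$, and $h-\cosh r=O(1/|m|)$. Thus $T$ acts as a scalar on a plane. It is not elliptic, by Lemma~\ref{lem:margulis}, so it is a vertical translation.

\smallskip\noindent\textbf{$t$ is a Heisenberg translation.}
Since $t$ commutes with $T$, it fixes the same point and is not loxodromic. If it had a non-trivial rotation part, then $t$ and $T$ would lie in a subgroup isomorphic to $\R\times U(1)$, in which $\langle T\rangle$ is cocompact. Some $t^pT^q$ with $p>0$ would then lie in the neighborhood $U$ of Lemma~\ref{lem:margulis}. This would force $\rho_k(c)^{pm+q}=1$ for large $k$, contrary to our lower bound on the order.

\smallskip\noindent\textbf{Conclusion.}
On the torus, $T_1$ and $T_2$ are limits of a pair of generators. They have distinct fixed points, by the Margulis lemma. So they preserve a complex line, on which they act as parabolic elements of $SL_2(\R)$ with distinct fixed points. Their commutator is therefore loxodromic. But it is a limit of parabolic elements.

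On the sphere, no limit generator $x_i$ adapted to $c_j$ fixes the fixed point of $T_j$. Otherwise the other generator on the same side of $c_j$ would fix it too, and the two would move some point by less than $\varepsilon_0$. They would then have a common fixed point in $\rho_k$ for large $k$. So the limit generators adapted to consecutive pivots among $c_1,\dots,c_6$ are cusped quadruples. Because the $a_j$ are odd, \eqref{eq:fan} shows that they are related by odd twists and rotations. For the same reason $c_2,c_3,c_4$ are distinct modulo $2$, so one of them, say $c_j$, is parallel. The quadruples adapted to $(c_j,c_{j-1})$, $(c_j,c_{j+1})$ and $(c_{j+1},c_{j+2})$ contradict Proposition~\ref{prop:chain}.
\end{proof}

We call an admissible representation \emph{exceptional} if no slope is loxodromic.

\begin{prop}\label{prop:exc}
Let $\rho$ be admissible.
\begin{enumerate}
\item If $\rho$ is not exceptional, its loxodromic slopes are dense in $\R P^1$.
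\item If $\rho$ is exceptional, then on the torus every slope has order at most a universal constant $f_0$. On the sphere the same holds for every slope $x_1x_2$ such that neither $x_1,x_2$ nor $x_3,x_4$ have a common fixed point.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that a slope $c$ and its whole fan are non-loxodromic. In the cases listed in (2), Lemmas~\ref{lem:lengths}(3) and~\ref{lem:powers} show that all powers of $c$ lie in a fixed compact set, after conjugation. By Lemma~\ref{lem:margulis}(1), their number is bounded. This proves (2).

We claim that in every case some non-zero power $\tau$ of the Dehn twist about $c$ fixes $\rho$ up to conjugacy in $PU(2,1)$. This is clear if $c$ has finite order. Otherwise we are on the sphere, and $c$ is non-trivial. Since the group is non-elementary, the two pairs cannot both have a common fixed point. By symmetry we may assume that $x_3,x_4$ have distinct fixed points. Then the $s_k$ take finitely many values, by Lemma~\ref{lem:powers}(2). So a power of $c$ commutes with $x_2$ and $x_1$, which proves the claim.

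Now suppose that an open interval contains no loxodromic slope. It contains some slope $c$ together with its whole fan. Every slope is moved into the interval by a power of $\tau$, so $\rho$ is exceptional.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:reps}]
It is enough to treat each family separately, and then to concatenate the two sequences.

For a finite sequence $\bb=(b_1,\dots,b_k)$ with pivots $c_0,\dots,c_{k+1}$, let $\mathcal A(\bb)$ be the set of admissible, non-exceptional representations for which all these pivots have length at most $L_0$. It is a subset of the real algebraic set $\operatorname{Hom}(\pi_1(\Sigma),SU(2,1))$, and it can only decrease when $\bb$ is extended. Since the Zariski topology is Noetherian, we can choose $\bb$ so that the Zariski closure of $\mathcal A(\bb)$ is minimal.

We claim that $\mathcal A(\bb)$ is empty. Suppose that it contains some $\rho$. Every slope in the open interval between $c_{k+1}$ and $c_k+c_{k+1}$ is a pivot of an extension of $\bb$. By Proposition~\ref{prop:exc}(1), we can extend $\bb$ so that its last pivot $c_j$ is loxodromic for $\rho$. By Lemma~\ref{lem:lengths}(2), we can then append six large odd terms, one at a time, so that $c_j,\dots,c_{j+5}$ are all loxodromic for $\rho$. Call the result $\bb'$.

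By Proposition~\ref{prop:twist} there is $f$ such that every element of $\mathcal A(\bb')$ maps one of these six pivots into
$$
Z=\{g\in SU(2,1): g\text{ has a repeated eigenvalue, or }g^{3\cdot f!}=1\}.
$$
This is a Zariski closed condition. It fails for $\rho$, because $Z$ contains no loxodromic element. So the closure of $\mathcal A(\bb')$ is strictly smaller than that of $\mathcal A(\bb)$, which proves the claim.

Now let $M$ contain $\bb$, and let $\rho$ be as in the statement. A homeomorphism of $\Sigma$ takes the pivots of an occurrence of $\bb$ to $c_0,\dots,c_{k+1}$. By Proposition~\ref{prop:pivots} and the claim, $\rho$ is exceptional.

It remains to see that this leaves finitely many groups. We use Lawton's theorem~\cite{L}. For a pair $A,B\in SU(2,1)$, it says that the traces of $A$, $B$, $AB$ and $AB^{-1}$ determine the character up to two possibilities, and that
\begin{multline}\label{eq:lawton}
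2\Re\tr[A,B]=|\tr AB-\tr A\tr B|^2+|\tr AB^{-1}-\tr A\,\overline{\tr B}|^2\\
-(|\tr A|^2-1)(|\tr B|^2-1)-2 .
\end{multline}
A non-elementary pair is completely reducible, and the invariant Hermitian form on each irreducible summand is unique up to scale. So a character comes from only finitely many conjugacy classes of such pairs.

For a bundle, the four slopes $A$, $B$, $AB$, $AB^{-1}$ have order at most $f_0$ by Proposition~\ref{prop:exc}(2). Hence there are finitely many conjugacy classes of pairs $(A,B)$.

For a knot, generators adapted to $(c_0,c_1)$ have the form $(A^{-1},A,B,B^{-1})$. The parabolic elements $A$ and $B$ generate the image, so neither fixes the fixed point of the other. The elements $AB$, $A^{-1}B$ and $[A,B]$ represent slopes. For the first two, the generators on each side are $A^{\pm1}$ and $B^{\pm1}$. For the third, the two sides generate conjugates of $\langle A,BAB^{-1}\rangle$ and $\langle B,ABA^{-1}\rangle$. So Proposition~\ref{prop:exc}(2) applies to all three, and their traces lie in a finite set.

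Replacing $B$ by $B^{-1}$ if needed, we have $\tr A=\tr B=2e^{i\theta}+e^{-2i\theta}$. For given values of $\tr AB$ and $\tr AB^{-1}$, the right-hand side of~\eqref{eq:lawton} is $(5+4\cos3\theta)^2$ plus a trigonometric polynomial of degree at most $4$. It is not constant, so $\theta$ takes finitely many values. Again there are finitely many conjugacy classes of pairs $(A,B)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\bb$ be given by Theorem~\ref{thm:reps}, lengthened if necessary so that the knots containing it are hyperbolic. By Lemma~\ref{lem:ends}, that theorem applies to the holonomy of any uniformization of a manifold containing $\bb$. We show that the terms $a_i$ of these manifolds are bounded. Appending one larger term to $\bb$ then proves the result.

For knots this is immediate. There are finitely many possible groups $\Gamma$, hence finitely many manifolds $\Gamma\backslash\Omega_\Gamma$, hence finitely many continued fractions.

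For bundles, there are finitely many possible pairs $(A,B)$. Consider two bundles $M,M'$, uniformized by groups $\Gamma,\Gamma'$ with the same pair. The group $\Gamma_0=\langle A,B\rangle$ is normal in both, so all three groups have the same domain of discontinuity $\Omega$. We claim that $M$ and $M'$ have a common finite cyclic cover.

The manifold $\Gamma_0\backslash\Omega$ is a cyclic cover of both. If one of these two covers is finite then so is the other, and we are done. Otherwise, let $P\subset\Gamma$ and $P'\subset\Gamma'$ be the peripheral images containing $[A,B]$. They have rank two and fix the same point $p$, and we have $\Gamma=\Gamma_0P$ and $\Gamma'=\Gamma_0P'$.

The group $\Gamma_0$ preserves no complex line. If it did, the rotations about that line would commute with $\Gamma$, and would give a circle action on the hyperbolic manifold $M$. So $\Gamma_0$ has trivial centralizer, and its normalizer is discrete. The stabilizer $G$ of $p$ in this normalizer is virtually nilpotent and preserves $\Lambda_\Gamma$. By the last assertion of Lemma~\ref{lem:ends}, $G$ is not cocompact on the Heisenberg group, so its Hirsch length is at most $2$. Hence $P$ and $P'$ have finite index in $G$, and $(\Gamma\cap\Gamma')\backslash\Omega$ is a finite cyclic cover of both manifolds. This proves the claim.

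The common cover has first Betti number one, so its fibration is unique. Thus some non-zero powers of the two monodromies are conjugate in $GL_2(\Z)$. It follows that the periodic sequences of $M$ and $M'$ have the same largest term.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Sequences of positive integers with sum $n$ correspond to binary strings of length $n-1$. There is a fixed string, of length $w$ say, whose presence forces an occurrence of $\bb$. The proportion of strings that avoid it is at most $(1-2^{-w})^{\lfloor(n-1)/w\rfloor}$. This proves the statement for bundles. Up to mirror image, a two-bridge knot with crossing number $n$ has a continued fraction with $\sum a_i=n$. The number of such knots is at least a constant times $2^n$ by~\cite{ES}, and the statement for knots follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A1} M. Acosta, \emph{Spherical CR uniformization of Dehn surgeries of the Whitehead link complement}, Geom. Topol. 23 (2019).

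\bibitem{A2} M. Acosta, \emph{On the limit set of a spherical CR uniformization}, arXiv:1910.11042.

\bibitem{B} B. H. Bowditch, \emph{Markoff triples and quasifuchsian groups}, Proc. London Math. Soc. 77 (1998).

\bibitem{CDP} M. Coornaert, T. Delzant, A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{D} M. Deraux, \emph{On spherical CR uniformization of 3-manifolds}, arXiv:1410.0659.

\bibitem{DF} M. Deraux, E. Falbel, \emph{Complex hyperbolic geometry of the figure eight knot}, Geom. Topol. 19 (2015).

\bibitem{ES} C. Ernst, D. W. Sumners, \emph{The growth of the number of prime knots}, Math. Proc. Cambridge Philos. Soc. 102 (1987).

\bibitem{FKR} E. Falbel, P.-V. Koseleff, F. Rouillier, \emph{Representations of fundamental groups of 3-manifolds into $PGL(3,\C)$: exact computations in low complexity}, Geom. Dedicata 177 (2015).

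\bibitem{G1} W. M. Goldman, \emph{Conformally flat manifolds with nilpotent holonomy and the uniformization problem for 3-manifolds}, Trans. Amer. Math. Soc. 278 (1983).

\bibitem{G2} W. M. Goldman, \emph{Complex hyperbolic geometry}, Oxford University Press, 1999.

\bibitem{JWX} Y. Jiang, J. Wang, B. Xie, \emph{A uniformizable spherical CR structure on a two-cusped hyperbolic 3-manifold}, arXiv:2101.09861.

\bibitem{J} T. J{\o}rgensen, \emph{On cyclic groups of M\"obius transformations}, Math. Scand. 33 (1973).

\bibitem{L} S. Lawton, \emph{Generators, relations and symmetries in pairs of $3\times3$ unimodular matrices}, J. Algebra 313 (2007).

\bibitem{LS} D. Lee, M. Sakuma, \emph{Epimorphisms between 2-bridge link groups: homotopically trivial simple loops on 2-bridge spheres}, Proc. London Math. Soc. 104 (2012).

\bibitem{MX1} J. Ma, B. Xie, \emph{Spherical CR uniformization of the magic 3-manifold}, arXiv:2106.06668.

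\bibitem{MX2} J. Ma, B. Xie, \emph{Spherical CR uniformizations of a sequence of hyperbolic 3-manifolds}, arXiv:2608.11571.

\bibitem{M} Y. N. Minsky, \emph{The classification of punctured-torus groups}, Ann. of Math. 149 (1999).

\bibitem{PW} J. R. Parker, P. Will, \emph{A complex hyperbolic Riley slice}, Geom. Topol. 21 (2017).

\bibitem{QA} J. Quijas-Aceves, \emph{Spherical CR uniformization for 7 links}, arXiv:2611.30797.

\bibitem{Sc} S. Schlich, \emph{Equivalence of primitive-stable and Bowditch actions of the free group of rank two on Gromov-hyperbolic spaces}, preprint.

\bibitem{S1} R. E. Schwartz, \emph{Degenerating the complex hyperbolic ideal triangle groups}, Acta Math. 186 (2001).

\bibitem{S2} R. E. Schwartz, \emph{Spherical CR geometry and Dehn surgery}, Ann. of Math. Studies 165, Princeton University Press, 2007.

\end{thebibliography}

\end{document}
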